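\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\U}{\mathbb U}
\newcommand{\HH}{\mathbb H}\newcommand{\one}{\mathbf 1}
\newcommand{\SLE}{\mathrm{SLE}}\newcommand{\ud}{\mathrm d}
\newcommand{\TV}{d_{\mathrm{TV}}}\newcommand{\dist}{\mathrm{dist}}

\title{Scaling Limit of the Parafermionic Observable\\
in Critical Random-Cluster Models}
\author{Claude}
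\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Smirnov's conjecture on the parafermionic observable of the critical
square-lattice random-cluster model for all cluster-weights $q\in[1,4)$. In a
Jordan domain with mesh $\delta$, the observable divided by $\delta^\sigma$
converges to a positive constant times $(\varphi')^\sigma$, where $\sigma$ is the
spin and $\varphi$ maps the domain conformally onto a strip. This was known for
the FK-Ising model ($q=2$). We also bound the failure of holomorphicity by a
power of $\delta$, and find exact asymptotics for a boundary connection
probability. Our input is the recent theorem that the Dobrushin interface
converges to $\SLE_\kappa$. The observable is polynomially smaller than the
probability that the interface visits an edge, so that theorem does not control
it directly. We close the gap with a Liouville theorem for SLE martingales.
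\end{abstract}

\tableofcontents

\section{Introduction}

The critical planar random-cluster model is expected to be described by a
conformal field theory. The most direct lattice trace of that theory is the
\emph{parafermionic observable} of Smirnov~\cite{Smi06} and Riva and
Cardy~\cite{RC06}, which has its roots in work of Fradkin and
Kadanoff~\cite{FK80}. It records the probability that an interface visits an
edge, twisted by a phase that depends on the winding. Smirnov conjectured that
its scaling limit is an explicit holomorphic function, and he proved this for the
FK-Ising model~\cite{Smi10}; see also~\cite{CS12}. That theorem led to the
convergence of FK-Ising interfaces~\cite{CDHKS14}. Feng, Peltola, and
Wu~\cite{FPW22} used a version of it with many marked points to compute FK-Ising
connection probabilities, and they point to discrete complex analysis as the
obstacle for other cluster-weights.

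For $q\ne2$, the observable satisfies only half of the discrete Cauchy-Riemann
equations. These are enough to prove continuity of the phase transition and
strong crossing estimates~\cite{DST17,DMT21}, but they do not determine the
observable. Conformal invariance was finally reached in 2026 by other means.
Duminil-Copin, Kozlowski, Lammers, and Manolescu~\cite{DKLM26} proved that the
six-vertex height function converges to the Gaussian free field. Averous,
Duminil-Copin, He, Lammers, and Manolescu~\cite{ADHLM26} treated $q=4$, and a
preprint of OpenAI~\cite{OAI26} proves convergence of the interface to SLE for
$q\in[1,4)$. These results describe macroscopic objects. To our knowledge, the
conjecture on the observable itself has remained open for every $q\neq2$. We
prove it here for $q\in[1,4)$.

\subsection{Random-cluster models in Dobrushin domains}

\paragraph*{Parameters.}
Fix $q\in[1,4)$ and define $\kappa\in(4,6]$, the \emph{spin} $\sigma$, and the
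four-arm exponent $\xi$ by
\[
\sqrt q=-2\cos(4\pi/\kappa),\qquad \sigma=\frac8\kappa-1,\qquad
\xi=\frac{(12-\kappa)(4+\kappa)}{8\kappa}.
\]
We have $1/3\le\sigma<1<\xi<2$, and
\begin{equation}\label{eq:gap}
\xi-2\sigma=\frac{(\kappa-4)(20-\kappa)}{8\kappa}>0 .
\end{equation}

\paragraph*{The model and its interface.}
A \emph{discrete Dobrushin domain} $(\Omega^\delta;a^\delta,b^\delta)$ is a simply
connected piece of $\delta\Z^2$ with two marked boundary points
(see~\cite[Section~3.1]{FPW22} with $N=1$). We identify it with the planar domain
it covers. The counterclockwise arc from $a^\delta$ to $b^\delta$ is free, and the
other arc is wired. The critical model gives a configuration a weight
proportional to $\sqrt q^{\,\#\text{open edges}}q^{\#\text{clusters}}$. Its loop
representation on the medial lattice consists of loops and one \emph{interface}
$\gamma$ from $a^\delta$ to $b^\delta$, with open edges on its left. A medial edge
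$e$ can be traversed in only one direction, which we write as a unit complex
number $u(e)$.

\paragraph*{Winding.}
For a simply connected domain $(\Omega;a,b)$, let $\varphi$ be a conformal map
onto $\R\times(0,1)$ sending $a$ to $-\infty$ and $b$ to $+\infty$. Its derivative
is unique. A \emph{lift} is a continuous branch of $\arg\varphi'$. Given a lift,
every simple arc from $a$ to $z\in\Omega$ that is smooth near $z$ has a
\emph{real direction} at $z$. This is the determination of its tangent angle that
varies continuously under isotopies and equals $-\arg\varphi'(z)$ when $\varphi$
maps the arc to a horizontal half-line. We write $W(e)$ for the real direction of
$\gamma$ at an edge $e\in\gamma$, so that $e^{iW(e)}=u(e)$.

\paragraph*{Scaling limits.}
We say that $(\Omega^\delta;a^\delta,b^\delta)$ \emph{approximates} a bounded
Jordan domain $(\Omega;a,b)$ if its two boundary arcs converge uniformly, as
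curves, to those of $\Omega$. We always choose the lifts so that they converge
too. We rely on the following result.

\begin{theorem}[\cite{OAI26}]\label{thm:input}
Let $q\in[1,4)$. If $(\Omega^\delta;a^\delta,b^\delta)$ approximates a bounded
Jordan domain $(\Omega;a,b)$, then the interface converges in law to chordal
$\SLE_\kappa$ from $a$ to $b$, in the uniform metric on curves modulo
reparameterization.
\end{theorem}

\subsection{The conjecture for parafermionic observables}

For a medial edge $e$ and an interior medial vertex $v$, set
\[
F^\delta(e)=\E\big[\one\{e\in\gamma\}\,e^{-i\sigma W(e)}\big],\qquad
F^\delta(v)=\frac12\sum_{e\sim v}F^\delta(e),
\]
where the sum runs over the four edges at $v$. The real direction of the last
edge of $\gamma$ is deterministic. Hence this is Smirnov's observable, defined
with the winding from $e$ to $b^\delta$, times a deterministic phase. At each
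interior medial vertex it satisfies~\cite{Smi06,RC06}
\begin{equation}\label{eq:CR}
\sum_{e\text{ entering }v}u(e)F^\delta(e)=\sum_{e\text{ leaving }v}u(e)F^\delta(e).
\end{equation}

\begin{conjecture}[Smirnov~\cite{Smi06}; see also~\cite{DS12}]\label{conj}
Up to a multiplicative constant, the vertex observable
$\delta^{-\sigma}F^\delta$ converges to $(\varphi')^\sigma$.
\end{conjecture}

The probability that $\gamma$ visits an interior edge is
$\delta^{1-\kappa/8+o(1)}$, and $1-\kappa/8<\sigma$. The conjecture therefore
asserts a cancellation by a power of $\delta$, and it identifies what is left.
Theorem~\ref{thm:input} has no rate, and its error at a single scale could exceed
the whole observable.

\subsection{Results: Convergence of the observable and boundary connections}

\begin{theorem}\label{thm:main}
For each $q\in[1,4)$ there is $C_q\in(0,\infty)$ with the following property. If
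$(\Omega^\delta;a^\delta,b^\delta)$ approximates a bounded Jordan domain
$(\Omega;a,b)$, then the vertex observable satisfies
\[
\delta^{-\sigma}F^\delta\ \longrightarrow\ C_q\,(\varphi')^\sigma
\qquad\text{locally uniformly in }\Omega .
\]
\end{theorem}

For a primal vertex $x$, let $e\sim x$ range over the four medial edges around
$x$, and put
\begin{equation}\label{eq:PQ}
P(x)=\sum_{e\sim x}F^\delta(e),\qquad Q(x)=\sum_{e\sim x}u(e)^2F^\delta(e).
\end{equation}
Relation~\eqref{eq:CR} is a discrete form of $\bar\partial P+\partial Q=0$; see
\eqref{eq:green}. So $Q$ measures the failure of holomorphicity. By~\eqref{eq:gap},
the next result shows that it is polynomially smaller than $\delta^\sigma$.

\begin{theorem}\label{thm:bounds}
Let $q\in[1,4)$ and $\nu\in(\sigma,\xi/2)$. There is $C<\infty$ such that, in every
discrete Dobrushin domain and at all interior vertices $v$ and $x$,
\[
|F^\delta(v)|\le C\Big(\frac{\delta}{\dist(v,\partial\Omega^\delta)}\Big)^{\sigma},
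\qquad
|Q(x)|\le C\Big(\frac{\delta}{\dist(x,\partial\Omega^\delta)}\Big)^{\nu}.
\]
\end{theorem}

The constant $C_q$ is also the amplitude of a connection probability. Consider
the model on $\Z\times\Z_{\ge0}$, wired along the negative half-line and free
along the positive one. Let $p(n)$ be the probability that $(n,0)$ is connected to
the wired half-line.

\begin{theorem}\label{thm:boundary}
For $q\in[1,4)$, as $n\to\infty$,
\[
p(n)\sim\frac{C_q}{2\sqrt2\,\sin\big((1-\sigma)\pi/4\big)}\,(\pi n)^{-\sigma}.
\]
\end{theorem}

\begin{remark}
Our proofs take Theorem~\ref{thm:input}, at present a preprint, as given. They do
not reprove it. We do not compute $C_q$; it is known that
$C_2=2^{1/4}$~\cite{Smi10}. We also do not treat $q=4$, $q<1$, or domains that
converge only in the Carath\'eodory sense.
\end{remark}

We view the observable at a fixed point as a function of the domain around that
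point, and proceed as follows.
\begin{itemize}[leftmargin=*]
\item We show that this function is almost local and almost continuous, with
errors that are small \emph{relative to its own size}. The main tool is an exact
coupling of the interfaces in nearby domains (Proposition~\ref{prop:coupling}).
\item Its large-scale limits are SLE martingales with polynomial growth. We prove
that they are conformally invariant, although this is not assumed, and then that
they are multiples of $(\varphi')^\sigma$ (Theorem~\ref{thm:liouville}).
\item An induction on scales gives Theorem~\ref{thm:main} with a normalization
$\delta^{\sigma+o(1)}$, unless the observable decays faster
(Proposition~\ref{prop:dichotomy}). Symmetry forces $Q$ to decay faster.
\item Relation~\eqref{eq:CR} then yields an almost conserved flux, which removes
the $o(1)$ from the exponent.
\end{itemize}
Several ideas are borrowed. Combining compactness with a Liouville theorem is
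familiar from elliptic regularity~\cite{AL87}. Ratio limits for positive arm
events appear in~\cite{GPS13}, and boundary influences are measured by crossing
events in~\cite{DM22}. Exploring from both ends follows Dub\'edat~\cite{Dub07}.
The iteration in Proposition~\ref{prop:conformal} is the classical argument that
norm-continuous one-parameter groups are smooth. The exponents
$1-\kappa/8+\kappa s^2/8$ below agree with the winding predictions of~\cite{DB02}.
Summing~\eqref{eq:CR} to reach the boundary is standard~\cite{DST17}.

\paragraph*{Organization of this article.}
Section~\ref{sec:stab} and Appendix~\ref{app} contain the coupling estimates.
Section~\ref{sec:liouville} proves the Liouville theorem, and
Section~\ref{sec:local} applies it to the lattice. Section~\ref{sec:norm} finds
the normalization and proves the three theorems above.

\section{Stability of the interface}\label{sec:stab}

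Throughout, we fix exponents $\nu$ and $\zeta$ with
\[
\sigma<\nu,\qquad \max(1,2\nu)<\zeta<\xi .
\]
This is possible for every $\nu\in(\sigma,\xi/2)$, and it implies $\nu<1$. We write
$B_r=(-r,r)^2$. To \emph{freeze} edges means to condition on their status. We use
the Markov property, the FKG inequality, and comparison of boundary
conditions~\cite{Gri06} without comment.

\subsection{Crossing estimates}

The following hold for $q\in[1,4)$ by~\cite{DST17,DMT21}.
\begin{itemize}[leftmargin=4em]
\item[(RSW)] If two opposite sides of a discrete topological rectangle are at
extremal distance at most $M$, then they are joined by an open path with
probability at least $c(M)>0$, for any boundary condition. The same holds for
dual paths.
\item[(MIX)] Changing the configuration outside $B_{2r}$ changes the probability
of an event in $B_r$ by at most a constant factor.
\item[(ARM)] Write $1$ for an open arm and $0$ for a dual arm. Disjoint arms from
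radius $r$ to radius $R$, of types $101$ in a half-plane or $10101$ in the plane,
have probability at most $C(r/R)^2$. With (RSW), types $101101$ have probability
at most $C(r/R)^{2+c}$.
\end{itemize}
We need two exponents:
\begin{equation}\label{eq:arms}
\PP[\text{four alternating arms cross }B_R\setminus B_r]\le C(r/R)^\zeta,
\qquad p(n)\ge n^{-\sigma-o(1)} .
\end{equation}
Both are standard consequences of Theorem~\ref{thm:input}. The $\SLE_\kappa$
exponents $\xi$ and $\sigma$ are given in~\cite{Wu18} for all $\kappa\in(4,8)$. The
transfer to the lattice~\cite{SW01,Wu18} uses only convergence of the interface,
arm separation, and quasi-multiplicativity. The last two hold for $q\in[1,4)$
by~\cite{DMT21}.

\subsection{States, explorations, and truncations}

\paragraph*{States.}
A \emph{state} $S$ is a simply connected domain $D\ni0$ with two distinct marked
prime ends and a lift. Let $f\colon\U\to D$ be conformal with $f(0)=0$ and
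$f'(0)>0$. The marked points are $f(e^{i\alpha})$ and $f(e^{i\beta})$, where the
reals $\alpha<\beta<\alpha+2\pi$ are fixed by $-\arg\varphi'(0)=(\alpha+\beta+\pi)/2$.
States converge when $f$ converges locally uniformly and $(\alpha,\beta)$
converges. With $t=-\log f'(0)$, $\theta=\beta-\alpha$, and
$\mu=(\alpha+\beta)/2$, we have
\begin{equation}\label{eq:Phi}
\Phi(S):=\varphi'(0)^\sigma
=\big(\tfrac2\pi e^{t}\sin\tfrac\theta2\big)^\sigma e^{-i\sigma(\mu+\pi/2)} .
\end{equation}
Let $r(S)=\sup\{r:B_r\subset D\}$. We write $e^{i\vartheta}S$ for the rotated
state, with all real directions increased by $\vartheta$. We also allow an
\emph{empty state}, on which all functions vanish.

A state is \emph{regular} if $f$ extends continuously to $\overline\U$ and is
injective on each of the two closed boundary arcs. The two arcs may touch each
other, and a marked point may be $\infty$. A \emph{good approximation} of a
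regular state is a sequence of discrete states, with mesh tending to zero, such
that $(\alpha_n,\beta_n)\to(\alpha,\beta)$ and $f_n\to f$ uniformly on $\overline\U$ in
the spherical metric. The approximations in Theorem~\ref{thm:main} are
good~\cite[Section~2.2]{Pom92}.

\paragraph*{Explorations.}
The interface of a state is $\gamma$ on the lattice and $\SLE_\kappa$ in the
continuum. The latter is reversible~\cite{MS16}. Explore the interface from both
ends until each end reaches $\overline B_\rho$. Let $X_\rho S$ be the remaining
state, which is empty if the interface misses the square. It inherits the lift
for which arcs keep their real directions.

Both marked points of $X_\rho S$ lie on $\partial B_\rho$. Hence the part of its
domain outside $\overline B_\rho$ splits into a \emph{wired side} and a
\emph{free side}. For $R>\rho$, the \emph{truncation} $X_{\rho,R}S$ is the
component of the origin in the intersection with $B_R$. Its new boundary is wired
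on the wired side and free on the free side.

SLE almost surely enters $B_\rho$ as soon as it hits $\partial B_\rho$. So the law
of $X_{\rho,R}S$ is weakly continuous in $S$. By Theorem~\ref{thm:input}, it is the
limit of its lattice versions when $S$ has an analytic Jordan boundary. In all
other domains we apply Theorem~\ref{thm:input} only to monotone events in Jordan
domains. Such events can be squeezed between polygonal approximations, so
lattice-scale conventions at the boundary play no role.

An \emph{$r$-environment} is a discrete state containing $B_r$ in which an
arbitrary set of edges outside $B_r$ has been frozen. We assume
$2\rho\le R\le r(S)/4$ in the rest of this section.

\begin{lemma}\label{lem:trunc}
There is a random variable $\Delta$, determined by $X_\rho S$, with
$\E[\Delta]\le C(\rho/R)^\zeta$, such that the following hold given $X_\rho S$, except
with probability at most $\Delta$.
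\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The interfaces of $X_\rho S$ and $X_{\rho,R}S$ coincide in a suitable
coupling. This holds on the lattice and for SLE.
\item On the lattice, a joint exploration of the two models outside $B_\rho$ leaves
the same unexplored state in both. Here $S$ may be any $4R$-environment.
\end{enumerate}
\end{lemma}

\begin{proof}
First freeze open all edges of the wired side outside $B_R$. In a monotone
coupling, reveal the dual clusters of the smaller configuration that meet these
edges. The revealed region is enclosed by edges that are open in both
configurations, so the two models agree beyond it. For (b), stop if a revealed
cluster reaches $\partial B_\rho$. For (a), the interfaces agree unless a revealed
cluster meets the free arc, and in that case the interface of $X_\rho S$ leaves
$B_R$. Now repeat on the free side, with open and dual exchanged.

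In each case, the probability of failure is at most three times the probability
of an event that, together with the two explored curves, produces four
alternating arms across $B_R\setminus B_\rho$. So (MIX) and~\eqref{eq:arms} bound
its expectation.

For SLE, we need the inequality
$\TV\le3\,\PP[\text{the curve reaches the removed sets}]$. By conformal
invariance, it concerns a disc with hulls removed along its two arcs. For
polygonal hulls it is the limit of the lattice inequality, and general hulls are
decreasing limits of polygonal ones. The bound on $\E[\Delta]$ passes to the limit
for analytic $S$, and extends to all $S$ by continuity.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $S_n$ be $4R$-environments with mesh tending to zero. Along a subsequence, the
states $X_{\rho,R}S_n$ can be coupled so that almost surely one of the following
holds: they are eventually empty; their marked points merge; or, up to a change of
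lifts, they form a good approximation of a regular state.
\end{lemma}

The proof is an arm count, given in Appendix~\ref{app}.

\subsection{Coupling the interfaces in nearby domains}

\begin{proposition}\label{prop:coupling}
Let $r(S)>4R$ and $\eta>0$. There is a neighborhood $\mathcal N$ of $S$ such that
\begin{equation}\label{eq:coupling}
\TV\big(X_{\rho,R}S^1,\,X_{\rho,R}S^2\big)\le\eta+C(\rho/R)^\zeta
\qquad\text{for all }S^1,S^2\in\mathcal N .
\end{equation}
If $S^1$ and $S^2$ are regular, the same bound holds for large $n$ for any good
approximations $S^1_n,S^2_n$ on a common lattice. The constant $C$ depends only on
$q$ and $\zeta$.
\end{proposition}

\begin{proof}
Total variation distance is lower semicontinuous and analytic states are dense.
So it suffices to prove the lattice statement.

\emph{Step 1: Monotone moves.}
Let $S^\epsilon$ be the state with coordinates $(f((1-\epsilon)\,\cdot),\alpha,\beta)$.
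If $\mathcal N$ is small, then $S^\epsilon$ lies inside each $S^1\in\mathcal N$. In the
disc coordinates of $S^1$, its boundary and marked points are then within
$2\epsilon$ of those of $S^1$. It is enough to compare $S^1_n$ with a fixed good
approximation of $S^\epsilon$. Distances to the boundary are measured in these disc
coordinates.

Take $\tau\gg\epsilon$. We freeze the layer between the two domains in six moves.
The first move freezes open the part along the wired arc at distance more than
$\tau$ from the marked points. The second freezes closed the corresponding part
along the free arc. What remains near each marked point is split by an arc from
the old marked point to the new one. It is frozen open on one side and closed on
the other, which makes four more moves. By duality, we may consider a move that
conditions on the event $E$ that a set $Z$ of edges is open. We take limits in the
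order $n\to\infty$, $\epsilon\to0$, $\tau\to0$.

\emph{Step 2: The configuration in $B_{2R}$.}
We claim that the density of the new law with respect to the old one on $B_{2R}$
tends to $1$ uniformly. Let $\ell$ be a crosscut separating $Z$ from $B_{2R}$. Let
$h^+$ (resp.\ $h^-$) be the probability of $E$ when all unfrozen edges on the
other side of $\ell$ from $Z$ are frozen open (resp.\ closed). The density lies in
$[h^-/h^+,h^+/h^-]$, so we must choose $\ell$ with $h^+/h^-\to1$.

For the first move, take $\ell$ with both ends on the wired arc. Take a second
such crosscut $\ell'$ between $\ell$ and $Z$, disjoint from $\ell$. Both depend only on
$\tau$ in disc coordinates. The region $U$ between $\ell$ and the wired arc is a
Jordan domain, because $S^1$ is regular. Let $\PP_U$ be the Dobrushin measure on
$U$ that is free on $\ell$, so that $h^-=\PP_U[E]$. Let $A$ be the event that its
interface avoids $\ell'$. On $A$, the set $Z$ lies in a wired subdomain of $U$.
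Therefore $\PP_U[E\mid A]\ge h^+$, and
\[
1\le\frac{h^+}{h^-}\le\frac{\PP_U[A\mid E]}{\PP_U[A]} .
\]
By Theorem~\ref{thm:input}, the numerator and denominator converge to the
probabilities that SLE avoids $\ell'$ in $U\setminus Z$ and in $U$. These are positive
and conformally invariant. Their ratio tends to $1$ as $\epsilon\to0$, uniformly in
$S^1\in\mathcal N$.

For a move near a marked point, take crosscuts $\ell_j$ around it at distances
$4^j\tau$, with corresponding values $h_j^\pm$. Then $h_j^+$ decreases and $h_j^-$
increases in $j$. By (RSW), an open path joins the two boundary arcs between
$\ell_j$ and $\ell_{j+1}$ with probability at least $c$. Conditioning on the
outermost such path gives
\[
h_{j+1}^-\ge c\,h_{j+1}^++(1-c)\,h_j^- .
\]
Hence $h_2^-\ge c\,h_2^+$ and $h_{j+1}^+-h_{j+1}^-\le(1-c)(h_j^+-h_j^-)$. The number of
available crosscuts tends to infinity as $\tau\to0$, and the claim follows.

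The density is an increasing function. If it is at least $1-\eta'$, then by FKG the
new law on $B_{2R}$ is $(1-\eta')$ times the old law plus $\eta'$ times a law that
dominates the old one. So the two full configurations have a coupling
$\omega\le\omega'$ in which they agree on $B_{2R}$ with probability tending to $1$.

\emph{Step 3: The interface in $B_R$.}
Fix a square $K\subset B_{2R}$. The events that $K$ contains a vertex to the left
of the interface, and that it contains one to the right, are monotone. Every
intermediate state lies, in the stochastic order, between two states. In the
first, a layer of width $2\tau$ along the closed wired arc of $S^1$ is frozen open.
In the second, such a layer along the closed free arc is frozen closed. Both are
bounded Jordan domains, again because $S^1$ is regular. By
Theorem~\ref{thm:input}, a move therefore changes the probabilities of the two
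events by $o(1)$. The interface visits $K$ exactly when both occur. As the
coupling is monotone, with probability $1-o(1)$ the interfaces $\gamma$ and $\gamma'$
both visit $K$ or both miss it.

Call a \emph{strand} an arc of the loop representation in $B_{2R}$ that meets
$B_R$ and ends on $\partial B_{2R}$. Tile $B_{7R/4}\setminus B_{5R/4}$ by squares of
side $R/m$. Each strand visits at least $cm$ of them. By~\eqref{eq:arms}, the
expected number of squares with four alternating arms to distance $R/4$ is
$O(m^{2-\zeta})=o(m)$. So for large $m$, with high probability, each strand visits
a square that no other strand visits. We fix $m$ first, and apply the previous
paragraph to all squares. With high probability, $\gamma$ and $\gamma'$ then contain
the same strands. Unless four arms cross $B_R\setminus B_\rho$, the two truncations
have the same domain and marked points.

Their lifts agree as well. The open path along the left of $\gamma$, up to its
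first visit to $\overline B_\rho$, is also open in $\omega'$. The dual path along
the right of $\gamma'$ is also dual in $\omega$. These paths join the boundary to the
common tip, and neither interface crosses them. So the two initial segments are
isotopic and have the same real direction at the tip. Composing the six couplings
proves the proposition.
\end{proof}

\section{A Liouville theorem for SLE martingales}\label{sec:liouville}

All interfaces in this section are $\SLE_\kappa$ curves.

\begin{definition}
Let $O$ be an open neighborhood of the origin. A measurable function $H$ on the
states contained in $O$ is a \emph{local observable} on $O$ if the following hold.
\begin{itemize}[leftmargin=3em]
\item[(O1)] $|H(S)|\le C(1+r(S)^{-\nu})$.
\item[(O2)] $H(S)=\E[H(S_T)]$ whenever the interface is explored from either end
up to a stopping time $T$, before it enters some fixed neighborhood of the origin.
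Here $S_T$ is the remaining state, and it is empty if the origin has been cut off.
\item[(O3)] $\E[H(X_{\rho,R}S)]\to H(S)$ as $\rho\to0$, whenever $4R\le r(S)$.
\end{itemize}
We set $\|H\|_R=\sup\{r(S)^\nu|H(S)|:S\text{ is contained in }B_R\}$.
\end{definition}

\begin{theorem}\label{thm:liouville}
Let $H$ be a continuous local observable on $\C$ with
$H(e^{i\pi}S)=e^{-i\sigma\pi}H(S)$. Then $H$ is a constant multiple of $\Phi$.
\end{theorem}

\subsection{Conformal invariance of local observables}

Conformal maps $\psi$ in this section satisfy $\psi(0)=0$ and $\psi'(0)=1$. They act
on states and preserve real directions at the origin.

\begin{lemma}\label{lem:basic}
Let $H$ be a local observable on $O$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $2\rho\le R\le r(S)/4$,
\begin{equation}\label{eq:K}
\big|H(S)-\E[H(X_{\rho,R}S)]\big|\le C\|H\|_R\,(\rho/R)^\zeta\rho^{-\nu}.
\end{equation}
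\item Let $Y'\subset Y$ have the same marked points and lift, with
$r(Y')\ge\rho$ and $\rho\le1$. If their interfaces can be coupled to coincide with
probability $1-p$, then $|H(Y)-H(Y')|\le C_H\,\rho^{-\nu}p^{1-\nu/\zeta}$.
\item There is $\epsilon>0$, independent of $H$ and $\lambda$, with the following
property. If $B_\lambda\subset O$ and $\psi\colon B_\lambda\to O$ is conformal with
$|\psi(z)-z|\le\epsilon|z|$, then $\|H\circ\psi-H\|_\lambda\le\frac12\|H\|_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (O2), $H(X_{\rho,R}S)$ is the conditional expectation of
$H(X_{\rho/2}X_{\rho,R}S)$. When the two interfaces in Lemma~\ref{lem:trunc}(a)
coincide, $X_{\rho/2}X_{\rho,R}S=X_{\rho/2,R}S$. So $\E[H(X_{\rho,R}S)]$ changes by at
most $C\|H\|_R(\rho/R)^\zeta\rho^{-\nu}$ when $\rho$ is halved. Sum over scales, using
$\zeta>\nu$ and (O3).

(b) Apply~\eqref{eq:K} to $Y$ and $Y'$, with outer radius $\rho/4$ and inner radius
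$\rho\,p^{1/\zeta}/8$. The two truncations agree with probability at least $1-p$.

(c) Let $S$ be contained in $B_\lambda$. By scaling, assume $r(S)=1$, and take
$R=1/5$. By~\eqref{eq:K},
\[
|H(\psi S)-H(S)|\le C\|H\|_\lambda\,\rho^{-\nu}
\big(\rho^\zeta+\TV(X_{\rho,R}\psi S,X_{\rho,R}S)\big).
\]
For fixed $\rho$, the last distance is at most $C\rho^\zeta+o(1)$ as $\epsilon\to0$,
uniformly in $S$. Indeed, take sequences $S_j$ and $\psi_j$ with $\epsilon_j\to0$.
Shifting both lifts by a multiple of $2\pi$ does not affect the distance. So along
a subsequence, $S_j$ and $\psi_jS_j$ have the same limiting coordinates
$(f,\alpha,\beta)$. If $\beta-\alpha\in(0,2\pi)$, use Proposition~\ref{prop:coupling}.
Otherwise both truncations are empty with probability tending to $1$. Now choose
$\rho$ small, and then $\epsilon$.
\end{proof}

\begin{proposition}\label{prop:conformal}
Let $H$ be a local observable on $\C$, and let $\psi$ be conformal on the domain
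$D$ of a state $S$. Then $H(\psi S)=H(S)$.
\end{proposition}

\begin{proof}
We first check that $H\circ\psi$ is a local observable on $D$. Property (O1)
follows from Koebe's theorem, and (O2) from conformal invariance of SLE. For (O3),
let $Y$ be a state in $D$. By (O2), $H(\psi Y)=\E[H(\psi X_\rho Y)]$. Conformal
invariance, Lemmas~\ref{lem:trunc}(a) and~\ref{lem:basic}(b), and Jensen's
inequality give
\[
\E\big|H(\psi X_\rho Y)-H(\psi X_{\rho,R}Y)\big|
\le C\rho^{-\nu}\,\E\big[\Delta^{1-\nu/\zeta}\big]\le C_R\,\rho^{\zeta-2\nu}.
\]
This tends to zero because $\zeta>2\nu$.

Thus $K=H\circ\psi-H$ is a local observable on $D$. Since $\psi(z)=z+O(z^2)$, there
is $c>0$ with the following property for small $\lambda$ and
$n=\lfloor c/\lambda\rfloor$. The iterates $\psi^k$ with $k\le n$ map $B_\lambda$ into
$D$ and satisfy $|\psi^k(z)-z|\le\epsilon|z|$. On states contained in $B_\lambda$,
\[
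nK=(H\circ\psi^n-H)-\sum_{k<n}(K\circ\psi^k-K).
\]
Lemma~\ref{lem:basic}(c) gives
$n\|K\|_\lambda\le\frac12\|H\|_\lambda+\frac n2\|K\|_\lambda$. Therefore
$\|K\|_\lambda\le\|H\|_\lambda/n\le C\lambda$. Finally, \eqref{eq:K} with $R=\lambda$ and
$\rho=\lambda/2$ yields
\[
|K(S)|\le C\|K\|_\lambda\,\lambda^{-\nu}\le C\lambda^{1-\nu}.
\]
Let $\lambda\to0$ and recall that $\nu<1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:liouville}}

Proposition~\ref{prop:conformal} with $\psi=f'(0)f^{-1}$ shows that
$H(S)=g(t,\alpha,\beta)$ for a continuous function $g$. Explore from the first
marked point, and use $t$ as time. By~\cite{SW05},
\[
\ud\alpha=\sqrt\kappa\,\ud B+\tfrac{6-\kappa}2\cot\tfrac\theta2\,\ud t,\qquad
\ud\beta=\cot\tfrac\theta2\,\ud t ,
\]
where $B$ is a Brownian motion. By (O2), $g$ is a local martingale along this
diffusion from every starting point. The coefficients are smooth, so $g$ solves
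the backward Kolmogorov equation in the sense of distributions. The same holds
for exploration from the second marked point. Substitute
$g=e^{(1-\kappa/8)t}\sin(\theta/2)^\sigma\,w$. The zeroth-order terms cancel, and the
two equations become
\begin{align*}
\partial_tw+\tfrac\kappa2\partial_\alpha^2w
 +\cot\tfrac\theta2\,(\partial_\beta-\partial_\alpha)w&=0,\\
\partial_tw+\tfrac\kappa2\partial_\beta^2w
 +\cot\tfrac\theta2\,(\partial_\beta-\partial_\alpha)w&=0 .
\end{align*}
Their difference gives $\partial_\mu\partial_\theta w=0$.

By the rotation hypothesis, $w$ has a Fourier expansion in $\mu$ with terms
$w_s(t,\theta)e^{-is\mu}$, where $s\in\sigma+2\Z$. No such $s$ is zero, so
$\partial_\theta w_s=0$. Either equation now reads $\partial_tw_s=\kappa s^2w_s/8$.
Hence the corresponding Fourier component of $g$ is
\[
c_s\,e^{(1-\kappa/8+\kappa s^2/8)t}\,\sin(\theta/2)^\sigma\,e^{-is\mu}.
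\]
By (O1), it is $O(e^{\nu t})$ as $t\to\infty$. If $s\ne\sigma$, then $|s|>1$, the
exponent exceeds $1>\nu$, and $c_s=0$. For $s=\sigma$, the exponent equals $\sigma$,
and the component is a multiple of~\eqref{eq:Phi}.\qed

\section{Lattice observables at large scales}\label{sec:local}

Let the mesh be $1$. Place the origin at a primal vertex and take
$s\in\{\sigma,\sigma-2\}$, or place it at a medial vertex and take $s=\sigma$. For a
discrete state or environment $S$, define
\[
G(S)=\E_S\Big[\sum_{e\sim0}\one\{e\in\gamma\}\,e^{-isW(e)}\Big].
\]
These are the values of $P$, $Q$, and $2F^1$ at the origin. Lattice symmetry gives
\begin{equation}\label{eq:rot}
G(e^{i\vartheta}S)=e^{-is\vartheta}G(S)
\end{equation}
for $\vartheta=\pi$, and also for $\vartheta=\pi/2$ when the origin is a primal vertex.
For $r\ge10$, let $N(r)$ be the supremum of $|G|$ over all $r$-environments. It is
bounded and non-increasing.

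By the Markov property, $G$ is a martingale under any exploration that stays away
from the origin. So Lemma~\ref{lem:trunc}(b) gives, for every $4R$-environment $S$
and $20\le\rho\le R/2$,
\begin{equation}\label{eq:Klat}
\big|G(S)-\E[G(X_{\rho,R}S)]\big|\le C(\rho/R)^\zeta N(\rho/2).
\end{equation}
The error is measured by $N$, which already includes all cancellations at scales
below $\rho/2$.

Call a scale $r$ \emph{$A$-controlled} if $N(r)>0$ and
\begin{equation}\label{eq:controlled}
N(y)\le A\,(r/y)^\nu N(r)\qquad\text{for }10\le y\le r .
\end{equation}

\begin{lemma}\label{lem:blowdown}
Let $r_n\to\infty$ be $A$-controlled scales. Along a subsequence, there is
$c\neq0$ such that
\[
G(r_nS_n)/N(r_n)\longrightarrow c\,\Phi(S)
\]
for every good approximation $S_n$, with mesh $1/r_n$, of a regular state $S$.
Moreover, there is $C_1$, independent of $A$ and of the sequence, such that
$C_1^{-1}\le|c|\le C_1$ and all limit points of $\lambda^\sigma N(\lambda r_n)/N(r_n)$ lie
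in $[C_1^{-1},C_1]$, for every $\lambda>0$.
\end{lemma}

\begin{proof}
Put $G_n=G(r_n\,\cdot)/N(r_n)$. Let $S^1,S^2$ be regular states in the neighborhood
of a state $S$ given by Proposition~\ref{prop:coupling}. By~\eqref{eq:Klat}
and~\eqref{eq:controlled}, for small $\rho$,
\[
\limsup_n|G_n(S^1_n)-G_n(S^2_n)|\le CA\rho^{-\nu}\big(\eta+(\rho/R)^\zeta\big).
\]
This is as small as we wish if we choose $\rho$ and then $\eta$. Extract a
subsequence that converges on a countable dense set of analytic states. We obtain
a continuous function $H$ on all states, with $G_n(S_n)\to H(S)$ for every good
approximation of a regular state. It satisfies (O1), and
$H(e^{i\pi}S)=e^{-i\sigma\pi}H(S)$.

For analytic $S$, Theorem~\ref{thm:input} and Lemma~\ref{lem:regular} let us pass to
the limit in~\eqref{eq:Klat}. For $\rho\le1$, we get
\[
\big|H(S)-\E[H(X_{\rho,R}S)]\big|\le CA(\rho/R)^\zeta\rho^{-\nu}.
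\]
By continuity, this holds for all $S$ with $r(S)>4R$, and hence for $r(S)\ge4R$. It
gives (O3). Applying it to both $S$ and $S_T$, with $R$ small, and letting
$\rho\to0$ gives (O2). By Theorem~\ref{thm:liouville}, $H=c\,\Phi$.

It remains to compare $|c|$ with $N$. Let
$n(\lambda)=\limsup_nN(\lambda r_n)/N(r_n)$. Apply~\eqref{eq:Klat} to environments that
almost attain $N(\lambda r_n)$, with rescaled radii $R=\lambda/4$ and
$\rho=2\lambda/L$, for a large constant $L$. Consider the cases of
Lemma~\ref{lem:regular}. If the marked points of the truncation merge, its
interface reaches $B_{\rho/2}$ with vanishing probability by (RSW), so $G_n$ tends
to zero. If the truncations form a good approximation, $|G_n|$ converges to a value
at most $C|c|\rho^{-\sigma}$. Bounded convergence gives
\[
n(\lambda)\le C|c|\,(\lambda/L)^{-\sigma}+CL^{-\zeta}\,n(\lambda/L),
\]
with $C$ independent of $A$ and $L$. Fix $L$ with $CL^{\nu-\zeta}\le1/2$ and iterate.
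The remainder vanishes because $n(y)\le Ay^{-\nu}$ for $y\le1$. Hence
$n(\lambda)\le C'|c|\lambda^{-\sigma}$.

Evaluating $G_n$ on a disc of radius $2\lambda$ with opposite marked points gives
$\liminf_nN(\lambda r_n)/N(r_n)\ge c'|c|\lambda^{-\sigma}$. At $\lambda=1$, these two
inequalities bound $|c|$ above and below, which completes the proof.
\end{proof}

\begin{proposition}\label{prop:dichotomy}
One of the following alternatives holds.
\begin{enumerate}[label=(\Roman*),leftmargin=*]
\item $N(r)=O(r^{-\nu})$.
\item All large scales are $A$-controlled for some $A$. There is a complex function
$\Lambda$ with $|\Lambda(r)|\asymp N(r)=r^{-\sigma+o(1)}$ such that
\begin{equation}\label{eq:ratio}
G(r_nS_n)/\Lambda(r_n)\longrightarrow\Phi(S)
\end{equation}
for every sequence $r_n\to\infty$ and every good approximation $S_n$, with mesh
$1/r_n$, of a regular state $S$.
\end{enumerate}
\end{proposition}

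\begin{proof}
Suppose that $r^\nu N(r)$ is unbounded. Scales at which it is at least half of its
running supremum are $2$-controlled, and there are arbitrarily large ones. Set
$A=8C_1^2$, and fix a power of two $M$ with $2C_1M^{\sigma-\nu}\le1$. By
Lemma~\ref{lem:blowdown} and a subsequence argument, every sufficiently large
$A$-controlled scale $r$ satisfies
\[
(2C_1)^{-1}\lambda^{-\sigma}\le N(\lambda r)/N(r)\le2C_1\lambda^{-\sigma},
\qquad\lambda=1,2,4,\dots,M .
\]
Then $Mr$ is $A$-controlled too. Indeed, for $y\le r$,
\[
N(y)\le A(r/y)^\nu\,2C_1M^\sigma N(Mr)\le A(Mr/y)^\nu N(Mr),
\]
and for $r\le y\le Mr$, monotonicity gives $N(y)\le8C_1^2(Mr/y)^\sigma N(Mr)$. By
induction, all scales $M^kr$ are $A$-controlled. So all large scales are
$AM^\nu$-controlled.

Fix a good approximation $S^\circ_r$, with mesh $1/r$, of a disc state $S^\circ$, and
put $\Lambda(r)=G(rS^\circ_r)/\Phi(S^\circ)$. Lemma~\ref{lem:blowdown} gives
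$|\Lambda|\asymp N$ and~\eqref{eq:ratio}. Applied to $2S^\circ$, the latter shows that
$\Lambda(2r)/\Lambda(r)\to2^{-\sigma}$. Hence $N(r)=r^{-\sigma+o(1)}$.
\end{proof}

\begin{corollary}\label{cor:Q}
The observable $Q$ satisfies alternative (I).
\end{corollary}

\begin{proof}
By~\eqref{eq:rot} with $s=\sigma-2$, a quarter turn multiplies $Q$ by
$-e^{-i\sigma\pi/2}$. It multiplies $\Phi$ by $e^{-i\sigma\pi/2}$. This is
incompatible with~\eqref{eq:ratio}.
\end{proof}

\section{Normalization: Proofs of Theorems~\ref{thm:main}--\ref{thm:boundary}}
\label{sec:norm}

\subsection{Summation by parts in the half-plane}

Take the rectangle $[-L,L]\times[0,L]$ with mesh $1$, with marked points at the
midpoints of the bottom and top sides. Let $F$ be a subsequential pointwise limit
of its edge observable as $L\to\infty$, and define $P$ and $Q$ by~\eqref{eq:PQ}. In
the half-plane, $\varphi'(z)=1/(\pi z)$, and we take the lift $-\arg z\in(-\pi,0)$.
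Put $k=1-\sigma$ and $J(e)=u(e)F(e)$. Thus $J(e)$ is the expectation of
$\one\{e\in\gamma\}e^{ikW(e)}$.

By~\eqref{eq:CR}, the flow $J$ has no divergence at interior vertices. At the
boundary the winding is deterministic. The interface passes the boundary medial
vertex below $(n,0)$, $n>0$, with probability $p(n)$. It enters with real direction
$-\pi/4$ and leaves with $\pi/4$. On the negative half-line, write $p(n)$ for the
probability of passing the $n$-th boundary vertex. There the two directions are
$5\pi/4$ and $3\pi/4$.

Let $g$ be smooth and compactly supported away from the origin. Sum $J(e)$ times
the increment of $g$ along $e$, over all edges. Each medial edge has length
$1/\sqrt2$ and borders exactly one primal vertex. So Taylor's formula gives
\begin{multline}\label{eq:green}
\frac1{\sqrt2}\sum_x\big(P\,\bar\partial g+Q\,\partial g\big)(x)\\
=2i\sin\frac{k\pi}4\,\Big(e^{ik\pi}\sum_{n<0}p(n)g(n)-\sum_{n>0}p(n)g(n)\Big)
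+O(\mathrm{err}(g)),
\end{multline}
where
\[
\mathrm{err}(g)=\sum_x\sup_{|z-x|\le2}|D^2g(z)|+\sum_{n\in\Z}\sup_{|z-n|\le2}|Dg(z)|.
\]
Corollary~\ref{cor:Q} gives $|Q(x)|\le C(1+\operatorname{Im}x)^{-\nu}$. Since $\nu<1$,
\begin{equation}\label{eq:Qsum}
\sum_{|x|\le r}|Q(x)|\le Cr^{2-\nu}.
\end{equation}

\begin{lemma}\label{lem:positive}
The observable $P$ satisfies alternative (II), and $\Lambda(r)/|\Lambda(r)|\to1$. Let
$h\ge0$ be smooth, supported in a compact subset of $\{\operatorname{Re}z>0\}$, and
not identically zero on $\R$. Then
\begin{equation}\label{eq:bdry}
r\Lambda(r)\int_0^\infty(\pi y)^{-\sigma}h(y)\,\ud y\ \sim\
4\sqrt2\,\sin\frac{k\pi}4\,\sum_{n>0}p(n)h(n/r).
\end{equation}
\end{lemma}

\begin{proof}
Take $g(z)=h(z/r)$ in~\eqref{eq:green}. Then $\mathrm{err}(g)=O(1)$, and the term with
$Q$ is $O(r^{1-\nu})$. Under alternative (I), the term with $P$ would also be
$O(r^{1-\nu})$. But the boundary sum is at least $r^{1-\sigma-o(1)}$
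by~\eqref{eq:arms}. So (II) holds.

Rectangles with $L/r\to\infty$, rescaled by $r$, are good approximations of the
half-plane. Therefore~\eqref{eq:ratio} gives $P(x)/\Lambda(r)\to(\pi z)^{-\sigma}$
whenever $x/r\to z\in\HH$. For $|x|\le Cr$, \eqref{eq:controlled} gives the integrable
bound $|P(x)/\Lambda(r)|\le C(r/(1+\operatorname{Im}x))^\nu$. Thus, for every
continuous $\chi$ with compact support away from the origin,
\begin{equation}\label{eq:weak}
\frac1{r^2\Lambda(r)}\sum_xP(x)\chi(x/r)\longrightarrow
\int_\HH(\pi z)^{-\sigma}\chi(z)\,\ud A(z).
\end{equation}
For $\chi=\bar\partial h$, Stokes' theorem shows that the integral equals
$\frac1{2i}\int_0^\infty(\pi y)^{-\sigma}h(y)\,\ud y$. Substituting
in~\eqref{eq:green} proves~\eqref{eq:bdry}. Its right-hand side is positive, which
gives the phase of $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:power}
For the observable $P$, the quantity $r^\sigma\Lambda(r)$ converges to some
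$C_*\in(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth real function that equals $1$ on $[0,1]$ and $0$ on
$[2,\infty)$. Define the flux
\[
\Psi(r)=\sum_xP(x)\,x^{-k}\,\bar\partial\big[\chi(|x|/r)\big].
\]
For $R>r$, apply~\eqref{eq:green} to $g(z)=z^{-k}\big(\chi(|z|/R)-\chi(|z|/r)\big)$. The
values $g(n)$ for $n>0$ and $e^{ik\pi}g(n)$ for $n<0$ are real. So the boundary term
is purely imaginary. A dyadic annulus of radius $y\ge r$ contributes $O(y^{-k})$ to
$\mathrm{err}(g)$. By~\eqref{eq:Qsum}, it contributes $O(y^{\sigma-\nu})$ to the term
with $Q$. Taking real parts and summing over scales, we get
\[
\operatorname{Re}\Psi(R)-\operatorname{Re}\Psi(r)=O(r^{\sigma-\nu}).
\]
Hence $\operatorname{Re}\Psi(r)=\Psi_\infty+O(r^{\sigma-\nu})$ for some real $\Psi_\infty$.

On the other hand, \eqref{eq:weak} and $\sigma+k=1$ give
\[
\Psi(r)\sim r^\sigma\Lambda(r)\,\pi^{-\sigma}\int_\HH\frac{\chi'(|z|)}{2|z|}\,\ud A(z)
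=-\tfrac12\pi^{1-\sigma}\,r^\sigma\Lambda(r).
\]
Since $\Lambda/|\Lambda|\to1$, the quantity $r^\sigma\Lambda(r)$ converges to a limit
$C_*\ge0$. If $C_*=0$, then $\Psi_\infty=0$ and $|\Lambda(r)|=O(r^{-\nu})$. This
contradicts $|\Lambda(r)|=r^{-\sigma+o(1)}$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:dichotomy} to the observable $2F^1(v)$. A quarter turn
exchanges the midpoints of horizontal and vertical edges, and multiplies both
the observable and $\Phi$ by $e^{-i\sigma\pi/2}$. So the two types of medial
vertices satisfy the same alternative, and in case (II) we may use the same
function $\tilde\Lambda$ for both.

Dilate a fixed Jordan domain by $r$. Take a smooth $h$ with compact support in it
and $\int h\,(\varphi')^\sigma\,\ud A\ne0$. Every medial edge has two endpoints and
borders one primal vertex, so
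\[
\sum_vF^1(v)h(v/r)=\sum_xP(x)h(x/r)+O(r).
\]
By Lemma~\ref{lem:power}, the right-hand side is asymptotic to
$C_*r^{2-\sigma}\int h\,(\varphi')^\sigma\,\ud A$. This rules out (I). There are two
medial vertices per primal vertex, so it also shows that
$\tilde\Lambda(r)\sim C_*r^{-\sigma}$.

Now let $v^\delta\to z\in\Omega$. The domains $\Omega^\delta-v^\delta$ form a good
approximation of $\Omega-z$. By~\eqref{eq:ratio} with $r=1/\delta$, we obtain
$\delta^{-\sigma}F^\delta(v^\delta)\to\frac12C_*\,\varphi'(z)^\sigma$. The sequence
$v^\delta$ was arbitrary, so the convergence is locally uniform, with $C_q=C_*/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
For the vertex observable, we have just shown that
$N(r)\asymp|\tilde\Lambda(r)|\asymp r^{-\sigma}$. The bound on $Q$ is
Corollary~\ref{cor:Q}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
By translation and comparison of boundary conditions, $p(n)$ is non-increasing
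for $n>0$. Insert $\Lambda(r)\sim2C_qr^{-\sigma}$ in~\eqref{eq:bdry}, and take $h$ with
support close to $1$, on either side of it. This squeezes $p(n)$ between two bounds
that tend to the stated asymptotics as the support shrinks.
\end{proof}

\appendix
\section{Regularity of explored domains: Proof of Lemma~\ref{lem:regular}}
\label{app}

Let $V_n$ be the wired side of $X_{\rho,R}S_n$. It is a Jordan domain, bounded by
the wired arc $w_n$ and an arc $I_n$ of $\partial B_\rho$. The path $w_n$ consists of
open edges and segments of $\partial B_R$. Next to each of these open edges, on the
side away from $V_n$, there is a dual vertex. It is joined to a marked point by a
dual path outside $V_n$, namely the right side of the explored interface.

Consider the pieces of $\partial V_n$ that cross a given annulus. The sectors
between consecutive pieces lie alternately inside and outside $V_n$. We claim
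that \emph{a sector outside $V_n$ that is bounded by two open pieces and does not
meet $I_n$ is crossed by a dual path.} Indeed, the exterior of $V_n$ in the sphere
is simply connected. So $I_n$ can be reached from the sector through only one of
the two circles of the annulus. The dual path that starts next to the other circle
must cross the sector.

Many crossings of an annulus by $\partial V_n$ therefore force many alternating
arms. By (RSW), (MIX), and the criterion of Aizenman and Burchard~\cite{AB99}, the
curves $\partial V_n$ are tight. Pass to an almost surely convergent subsequence,
and suppose that the limit is nonempty with distinct marked points. If the
limiting curve has a double point $z$, then there is $d>0$ with the following
property. For every small $\eta$ and all large $n$, at least four pieces of
$\partial V_n$ cross the annulus around $z$ with radii $\eta$ and $d$. There are three
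cases.
\begin{itemize}[leftmargin=*]
\item If $z$ lies on neither $\partial B_\rho$ nor $\partial B_R$, all pieces are open
for small $d$. Two sectors outside $V_n$ carry dual arms, so we have arms of type
$101101$. By (ARM), this occurs somewhere with probability
$O(\eta^{-2}\eta^{2+c})$.
\item If $z$ lies on a side of one of the two squares, order the pieces in the
half-plane that contains them. Only the first and the last can run along that
side. The sector between the second and third lies outside $V_n$. This gives arms
of type $101$ in a half-plane, which occur somewhere along the sides with
probability $O(\eta^{-1}\eta^2)$.
\item If $z$ is a corner, there is an open arm from it. This has probability
$O(\eta^c)$ by (RSW).
\end{itemize}
Letting $\eta\to0$ and then $d\to0$, we see that the limit of $\partial V_n$ is almost
surely a Jordan curve. By duality, the same holds for the free side.

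The domain of $X_{\rho,R}S_n$ is the union of its two sides and the inner square.
So its two boundary arcs converge uniformly to simple arcs, and the complements of
these domains are uniformly locally connected. The conformal maps therefore
converge uniformly on $\overline\U$~\cite[Corollary~2.4]{Pom92}. After a change of
lifts, the states form a good approximation of a regular state.\qed

\end{document}
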